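\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\MM}{{\mathcal M}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\Al}{{\mathfrak A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\pa}{{\sf PA}}
\newcommand{\zfc}{{\sf ZFC}}
\newcommand{\gch}{{\sf GCH}}
\newcommand{\ma}{{\sf MA}}
\newcommand{\rest}{{\upharpoonright}}
\DeclareMathOperator{\Lt}{Lt}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\dom}{dom}
\newcommand{\stmt}[2]{\bigskip{\sc #1}: {\em #2}\bigskip}
\newcommand{\defn}[2]{\bigskip{\sc #1}: #2\bigskip}
\newcommand{\pf}{{\it Proof}. }

\title[The Lattice Problem]{The Independence of the Lattice Problem \\ for Models of Arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The lattice of elementary substructures of a model of Peano Arithmetic is always $\aleph_1$-algebraic. We show that the converse is not provable in \zfc: it is consistent with \gch\ that there is a counterexample with $\aleph_3$ compact elements, or with $\aleph_2$ if a Mahlo cardinal is consistent. Under Martin's Axiom there is no counterexample with fewer than $2^{\aleph_0}$ compact elements. The unrestricted converse is equivalent to a partition property of algebras.
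\end{abstract}

\maketitle

Throughout, $\MM,\NN,\KK$ are models of Peano Arithmetic (\pa), and $M,N,K$ are their universes. When $\MM\preccurlyeq\NN$, the models $\KK$ with $\MM\preccurlyeq\KK\preccurlyeq\NN$ form the {\em interstructure lattice} $\Lt(\NN/\MM)$. If $\MM$ is the prime submodel of $\NN$, we write just $\Lt(\NN)$, and any lattice isomorphic to some $\Lt(\NN)$ is a {\em substructure lattice}. An algebraic lattice is {\em $\aleph_1$-algebraic} if there are only countably many compact elements below each compact element. Its {\em weight} is the number of its compact elements. For countable $\MM$, the lattice $\Lt(\NN/\MM)$ is $\aleph_1$-algebraic; hence, so is every substructure lattice.

The lattice problem, which goes back to Gaifman \cite{ga} and Paris \cite{p72}, asks which lattices are substructure lattices. It is the subject of \cite[Chap.~4]{ks} and of the survey \cite{ak}. For distributive lattices, the obvious necessary condition is the only one.

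\stmt{Theorem A}{{\rm (Mills \cite{mills}; see also \cite{p72})} A distributive lattice is a substructure lattice iff it is $\aleph_1$-algebraic.}

Beyond the distributive case, Wilkie \cite{wi} realized the pentagon and Paris \cite{p77} the diamond. Schmerl \cite{s86,s93,s10} used cofinal extensions to realize many more finite lattices, and also the bounded algebraic lattices of countable weight. To our knowledge, no $\aleph_1$-algebraic lattice has ever been shown not to be a substructure lattice, even under additional axioms. Our main result is that there can be one, so the word ``distributive'' cannot be removed from Theorem~A in \zfc.

\stmt{Theorem B}{If \zfc\ is consistent, then so is $\zfc+\gch$ together with the following: there is an $\aleph_1$-algebraic lattice of weight $\aleph_3$ that is not isomorphic to $\Lt(\NN/\MM)$ for any countable $\MM$ and any $\NN\succcurlyeq\MM$. In particular, it is not a substructure lattice. If the existence of a Mahlo cardinal is consistent, then $\aleph_3$ can be replaced by $\aleph_2$.}

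Martin's Axiom decides the same question the other way.

\stmt{Theorem C}{Suppose that $\ma_\kappa$ holds or that $\kappa=\aleph_1$. Let $L$ be an $\aleph_1$-algebraic lattice of weight at most $\kappa$. Then every countable nonstandard $\MM$ has a cofinal extension $\NN$ such that $\Lt(\NN/\MM)\cong L$. In particular, $L$ is a substructure lattice.}

The last sentence follows by letting $\MM$ be a nonstandard prime model. Together, Theorems~B and~C show that the statement
\begin{quote}
{\em every $\aleph_1$-algebraic lattice of weight at most $\aleph_3$ is a substructure lattice}
\end{quote}
is independent of \zfc. The same goes for $\aleph_4$ or $\aleph_\omega$ in place of $\aleph_3$ and, granted the consistency of a Mahlo cardinal, for $\aleph_2$. The case $\kappa=\aleph_1$ of Theorem~C, which includes the finite lattices, shows that $\aleph_2$ cannot be lowered.

With no bound on the weight, we identify the set theory involved exactly. Call an algebra with countably many operations {\em exhaustible} if it is the union of an increasing $\omega$-sequence of locally finite partial algebras on the same universe (Definition~1.3).

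\stmt{Theorem D}{The following are equivalent.
\begin{itemize}
\item[(1)] Every $\aleph_1$-algebraic lattice is a substructure lattice.
\item[(2)] For every $\aleph_1$-algebraic $L$, every countable nonstandard $\MM$ has a cofinal extension $\NN$ such that $\Lt(\NN/\MM)\cong L$.
\item[(3)] Every algebra with countably many operations is exhaustible.
\end{itemize}}

By Theorem~B, these statements consistently fail. We do not know whether \zfc\ refutes them outright.

The paper has six sections. The first fixes notation and describes the earlier work that we use. The second contains the arithmetic obstruction behind Theorem~B, and the third contains the forcing that completes its proof. The fourth is finite combinatorics, which is applied in \S5 to prove Theorem~C. Theorem~D is proved in \S6.

\section{Preliminaries}

\subsection{Notation} All extensions of models are elementary. If $\MM\preccurlyeq\NN$ and $X\subseteq N$, then $\MM(X)$ is the submodel of $\NN$ generated by $M\cup X$. Its elements are the values $t(\bar x)$, where $\bar x$ comes from $X$ and $t$ is a total function definable with parameters from $M$. We call such a $t$ {\em $\MM$-definable}, and use the same letter for its interpretation in any extension. The compact elements of $\Lt(\NN/\MM)$ are the models $\MM(a)$ for $a\in N$, and meets are intersections. The $i$th term of the sequence coded by $w$ is $(w)_i$. Our reference for forcing is \cite{jech}.

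\subsection{Some Context} In studying the theories of minimal cofinal extensions, Schmerl \cite{s21} considers extensions generated by an element filling the standard cut. He shows that this property passes to finitely generated intermediate models, by means of the following observation. It is the reason that small elements can be located in \S2.

\stmt{Proposition 1.1}{{\rm (\cite[Proposition 2.1]{s21})} If $a\in\KK(n)$, then there is $m\le n$ such that $\KK(m)=\KK(a)$.}

\pf Let $a=s(n)$, where $s$ is $\KK$-definable, and let $m$ be least such that $s(m)=a$. \qed

\bigskip

The construction in \S5 follows the usual plan of \cite{s86} and \cite[Chap.~4]{ks}, in which definable equivalence relations are made canonical on a decreasing sequence of large sets. Our large sets come from the Ramsey theorem of Hubi\v{c}ka and Ne\v{s}et\v{r}il \cite{hn} for structures with functions. Its relational version was applied to models of \pa\ by Abramson and Harrington \cite{ah}. We make no use of congruence lattices of finite algebras, which, as announced in \cite{oai}, do not include all finite lattices.

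There is a parallel in the Turing degrees. Abraham and Shore \cite{as} characterized the initial segments of size $\aleph_1$, and Groszek and Slaman \cite{gs} showed that the characterization consistently fails at $\aleph_2\le 2^{\aleph_0}$. Their counterexample is locally finite. The obstruction here is of a different kind, since locally finite semilattices of every size are realized in models of \pa\ (Corollary~5.2).

\subsection{Lattices and Algebras} An {\em algebra} $\Al$ is a set $A$ with countably many partial operations, each of positive finite arity. The subsets of $A$ closed under all the operations form the lattice $\Sub(\Al)$. The closure of $X$ is $\langle X\rangle$. The compact elements of $\Sub(\Al)$ are the closures of finite sets. These are countable, so $\Sub(\Al)$ is $\aleph_1$-algebraic. The converse is standard.

\stmt{Proposition 1.2}{Every $\aleph_1$-algebraic lattice $L$ is isomorphic to $\Sub(\Al)$ for an algebra $\Al$ whose universe is the set of nonzero compact elements of $L$.}

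\pf Use the join together with unary operations $p_j$, $j<\omega$, such that the $p_j(a)$ are all the nonzero compact elements $\le a$. The closed sets are the ideals of the semilattice of compact elements, with $0$ removed. \qed

\defn{Definition 1.3}{An {\bf instance} of $\Al$ is a pair $(f,\bar a)$, where $f$ is an operation of $\Al$ and $\bar a\in\dom(f)$. Its {\bf arguments} are the entries of $\bar a$ and its {\bf value} is $f(\bar a)$. Let $c$ color the instances with natural numbers. A set $X\subseteq A$ is {\bf $n$-closed} if it contains the value of every instance of color at most $n$ whose arguments are in $X$. The coloring $c$ is an {\bf exhaustion} if, for every $n$, each finite subset of $A$ is included in a finite $n$-closed set. If there is an exhaustion, then $\Al$ is {\bf exhaustible}.}

A finite nonempty set $P\subseteq N$ is {\bf free} over $\KK\preccurlyeq\NN$ if $J\mapsto\KK(J)$ is an isomorphism from the lattice of all subsets of $P$ onto $\Lt(\KK(P)/\KK)$.

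\stmt{Lemma 1.4}{Suppose that every singleton is closed in $\Al$ and that $\Sub(\Al)\cong\Lt(\NN/\MM)$. Then $A$ can be identified with a subset of $N$ so that:
\begin{itemize}
\item[(1)] $\MM(X)\cap A=\langle X\rangle$ for every $X\subseteq A$;
\item[(2)] if $Y\subseteq A$, $P\subseteq A\setminus Y$ is finite and nonempty, and $Y\cup J$ is closed for every $J\subseteq P$, then $P$ is free over $\MM(Y)$.
\end{itemize}}

\pf Let $\Phi$ be the isomorphism. Each $\{a\}$ is compact, so we can identify $a$ with a generator of $\Phi(\{a\})$ over $\MM$. Since $\Phi$ preserves arbitrary joins, $\Phi(\langle X\rangle)=\MM(X)$. Thus $b\in\MM(X)$ iff $\Phi(\{b\})\subseteq\Phi(\langle X\rangle)$ iff $b\in\langle X\rangle$, proving (1). For (2), restrict $\Phi$ to the interval from $Y$ to $Y\cup P$. \qed

\section{Tangled Families}

The next lemma is the only place where the obstruction uses overspill. It says that a sequence which can be defined from each of two disjoint parts of a free set is already coded over a single member of that set.

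\stmt{Lemma 2.1}{Suppose that $P$ is free over $\KK$ and that $P_0,P_1\subseteq P$ are disjoint. Let $u$ be a $\KK(P_0)$-definable function and $v$ a $\KK(P_1)$-definable function such that $u(i)=v(i)$ for all $i<\omega$. Then there are $p\in P$ and $w\in\KK(p)$ such that $(w)_i=u(i)$ for all $i<\omega$.}

\pf The model $\KK(P)$ is nonstandard, being a proper extension of $\KK$. By overspill, there is a nonstandard $n\in\KK(P)$ such that $u(x)=v(x)$ for all $x<n$.

We claim that there are $p\in P$ and a nonstandard $m\le n$ with $m\in\KK(p)$. If $n\in K$, then $m=n$ works with any $p$. Otherwise, freeness gives $\KK(n)=\KK(J)$ for some nonempty $J\subseteq P$. Let $p\in J$. By Proposition~1.1, there is $m\le n$ such that $\KK(m)=\KK(p)$. Then $m\notin K$, so $m$ is nonstandard.

Let $w$ be the least code of $\langle u(x):x<m\rangle$. It is also the least code of $\langle v(x):x<m\rangle$. Hence, by freeness,
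$$w\in\KK(P_0\cup\{p\})\cap\KK(P_1\cup\{p\})=\KK(p). \qed$$

\defn{Definition 2.2}{A family $\langle f_\gamma:\gamma\in\Gamma\rangle$ of partial functions from $\Lambda$ to $\Lambda$ is {\bf tangled} if, for every $c:\Gamma\times\Lambda\to\omega$, there are $n<\omega$, distinct $\gamma_0,\gamma_1,\gamma_2,\gamma_3\in\Gamma$ and distinct $x_0,x_1,x_2,\ldots\in\Lambda$ such that
$$f_{\gamma_j}(x_i)=x_{i+1}\quad\mbox{and}\quad c(\gamma_j,x_i)=n$$
whenever $j<4$, $i<\omega$ and $i\equiv j\pmod 2$.}

Thus, there is an infinite path of one color that is traced both by alternating $f_{\gamma_0}$ with $f_{\gamma_1}$ and by alternating $f_{\gamma_2}$ with $f_{\gamma_3}$.

Given a family $\mathcal F=\langle f_\gamma:\gamma\in\Gamma\rangle$, let $\Al_{\mathcal F}$ be the algebra whose universe is the disjoint union of $\Gamma\times2$ and $\Lambda\times2$ and whose only operation is
$$(\gamma,\varepsilon)*(x,\varepsilon)=(f_\gamma(x),1-\varepsilon),$$
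for $\gamma\in\Gamma$, $x\in\dom(f_\gamma)$ and $\varepsilon<2$. In all other cases $*$ is undefined. Singletons are closed. When $\Gamma$ and $\Lambda$ are infinite, $\Sub(\Al_{\mathcal F})$ is an $\aleph_1$-algebraic lattice of weight $|\Gamma|+|\Lambda|$.

\stmt{Theorem 2.3}{If $\mathcal F$ is tangled, $\MM$ is countable and $\MM\preccurlyeq\NN$, then $\Lt(\NN/\MM)\not\cong\Sub(\Al_{\mathcal F})$.}

\pf Suppose otherwise, and regard the universe of $\Al_{\mathcal F}$ as a subset of $N$, as in Lemma~1.4. If $x\in\dom(f_\gamma)$, then by Lemma~1.4(1) there are $\MM$-definable binary functions $t_0,t_1$ such that
$$t_\varepsilon\big((\gamma,\varepsilon),(x,\varepsilon)\big)=(\gamma,\varepsilon)*(x,\varepsilon)\qquad(\varepsilon<2).$$
There are only countably many pairs $(t_0,t_1)$. Let $c(\gamma,x)$ be the index of one such pair in a fixed enumeration, and let $c(\gamma,x)=0$ if $x\notin\dom(f_\gamma)$.

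Get $n$, the $\gamma_j$'s and the $x_i$'s from Definition~2.2, and let $(t_0,t_1)$ be the pair with index $n$. Put
$$k_j=(\gamma_j,\ j\bmod2),\qquad y_i=(x_i,\ i\bmod2),$$
and let $P=\{k_0,k_1,k_2,k_3\}$ and $Y=\{y_i:i<\omega\}$. Then $k_j*y_i$ is defined iff $i$ and $j$ have the same parity $\varepsilon$, in which case
$$k_j*y_i=y_{i+1}=t_\varepsilon(k_j,y_i).$$
So $Y\cup J$ is closed for each $J\subseteq P$. By Lemma~1.4(2), $P$ is free over $\KK=\MM(Y)$.

Define $u$ and $v$ by recursion in $\NN$: let $u(0)=v(0)=y_0$ and, if $z$ has parity $\varepsilon$,
$$u(z+1)=t_\varepsilon(k_\varepsilon,u(z)),\qquad v(z+1)=t_\varepsilon(k_{2+\varepsilon},v(z)).$$
Then $u$ is $\KK(k_0,k_1)$-definable, $v$ is $\KK(k_2,k_3)$-definable, and $u(i)=v(i)=y_i$ for $i<\omega$. By Lemma~2.1, there are $p\in P$ and $w\in\KK(p)$ such that $(w)_i=y_i$ for all $i<\omega$.

Let $\ell<\omega$ be such that $w\in\MM(p,y_0,\ldots,y_\ell)$. This model includes all of $Y$, so $Y\subseteq\langle p,y_0,\ldots,y_\ell\rangle$ by Lemma~1.4(1). But $p$ acts only on the $y_i$'s of one parity. Therefore,
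$$\langle p,y_0,\ldots,y_\ell\rangle\subseteq\{p,y_0,\ldots,y_{\ell+1}\},$$
contradicting that $Y$ is infinite. \qed

\section{Proving Theorem B}

It remains to force a tangled family. The first step is to show that a single generic function can follow either half of one path, with the same color on both halves. The elementary submodel is used as in the familiar proof of the Erd\H{o}s--Rado Theorem. Stronger conditions are smaller.

\stmt{Lemma 3.1}{Let $\lambda>2^{\aleph_0}$ be a cardinal and $\mathbb Q$ a countably closed partial order. Let $\dot f$ and $\dot c$ be $\mathbb Q$-names for functions $\lambda\to\lambda$ and $\lambda\to\omega$. Suppose that each $q\in\mathbb Q$ has a set $d(q)\subseteq\lambda$ of size at most $2^{\aleph_0}$ such that, whenever $x\in\lambda\setminus d(q)$ and $y<\lambda$, some extension of $q$ forces $\dot f(x)=y$.

Then there are $n<\omega$, distinct $x_0,x_1,\ldots<\lambda$ and $q^0,q^1\in\mathbb Q$ such that
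$$q^\varepsilon\Vdash\dot f(x_i)=x_{i+1}\wedge\dot c(x_i)=n$$
whenever $\varepsilon<2$ and $i\equiv\varepsilon\pmod2$.}

\pf For large regular $\theta$, let $H\prec H(\theta)$ have size $2^{\aleph_0}$, be closed under $\omega$-sequences, and contain $\lambda,\mathbb Q,\dot f,\dot c,d$ and all ordinals $\le2^{\aleph_0}$. Fix $\delta\in\lambda\setminus H$ and let
$$\mathcal D=\{D\in H:\delta\in D\subseteq\lambda\}.$$
This family is closed under countable intersections and, by elementarity, each of its members meets $H$. Call $Y\subseteq\lambda$ {\em large} if $Y\cap D\cap H\ne\varnothing$ for all $D\in\mathcal D$. Then every member of $\mathcal D$ is large, and if a countable union is large, then one of its terms is large. If $q\in\mathbb Q\cap H$, then $d(q)\subseteq H$, so $\lambda\setminus d(q)\in\mathcal D$.

For $q\in\mathbb Q$ and $n<\omega$, let
\begin{align*}
R(q,n)&=\{(x,y):\mbox{some }q'\le q\mbox{ forces }\dot f(x)=y\wedge\dot c(x)=n\},\\
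Y(q,n)&=\{x:(x,\delta)\in R(q,n)\}.
\end{align*}
These sets shrink as $q$ is extended, and $\lambda\setminus d(q)\subseteq\bigcup_nY(q,n)$.

\smallskip

{\sf Claim}: There are $n<\omega$ and $q\in\mathbb Q\cap H$ such that $Y(q',n)$ is large for all $q'\le q$ in $H$.

\smallskip

If not, choose $p_0\ge p_1\ge\cdots$ in $H$ such that no $Y(p_n,n)$ is large. This sequence belongs to $H$, so it has a lower bound $q\in H$. Then no $Y(q,n)$ is large, although their union includes $\lambda\setminus d(q)$. This proves the claim.

Fix such $n$ and $q$. Let $q_0=q_1=q$ and choose $x_0\in Y(q_0,n)\cap H$. Suppose that we have $x_0,\ldots,x_i\in H$ and conditions $q_0,\ldots,q_{i+1}\le q$ in $H$, with $x_i\in Y(q_i,n)$. The set
$$D=\{y:(x_i,y)\in R(q_i,n)\}\setminus\{x_0,\ldots,x_i\}$$
belongs to $H$ and contains $\delta$. As $Y(q_{i+1},n)$ is large, we can choose
$$x_{i+1}\in Y(q_{i+1},n)\cap D\cap H.$$
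By elementarity, there is $q_{i+2}\le q_i$ in $H$ forcing $\dot f(x_i)=x_{i+1}$ and $\dot c(x_i)=n$. This completes the recursion. Let $q^\varepsilon$ be a lower bound of $q_\varepsilon\ge q_{\varepsilon+2}\ge q_{\varepsilon+4}\ge\cdots$. \qed

\bigskip

The conditions $q^0$ and $q^1$ need not be compatible. We will use them on different coordinates of a product.

\stmt{Theorem 3.2}{Assume \gch.
\begin{itemize}
\item[(a)] Some forcing extension satisfies \gch\ and has a tangled family with $\Gamma=\omega_3$ and $\Lambda=\omega_2$.
\item[(b)] If there is a Mahlo cardinal, then some forcing extension satisfies \gch\ and has a tangled family with $\Gamma=\Lambda=\omega_2$.
\end{itemize}}

\pf We treat the two cases together, using the following data.

\smallskip

(a) Let $\kappa=\omega_3$ and $\Lambda=\omega_2$, and let $\lambda_\gamma=\omega_2$ for all $\gamma<\kappa$. Let $S$ be the set of $\gamma<\kappa$ of cofinality $\omega_2$. ``Small'' means of size at most $\aleph_1$.

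\smallskip

(b) Let $\kappa=\Lambda$ be Mahlo, and let $\lambda_\gamma=\gamma$ for $\gamma<\kappa$. Let $S$ be the set of inaccessible $\gamma<\kappa$. ``Small'' means countable.

\smallskip

In both cases $S$ is stationary in $\kappa$. Let $\PP$ consist of the small functions $p$ whose domains consist of pairs $(\gamma,x)$ with $\gamma<\kappa$ and $x<\lambda_\gamma$, and which satisfy $p(\gamma,x)<\lambda_\gamma$. Order $\PP$ by reverse inclusion. It adds generic functions $f_\gamma:\lambda_\gamma\to\lambda_\gamma$ for $\gamma<\kappa$. Splitting conditions by their first coordinates gives $\PP\cong\PP_{<\gamma}\times\PP_{\ge\gamma}$, and all these orders are countably closed.

In case (a), $\PP$ adds $\aleph_3$ Cohen subsets of $\omega_2$. It preserves cardinals and \gch, as does each $\PP_{<\gamma}$. In case (b), $\PP$ is a version of the L\'evy collapse: it has the $\kappa$-c.c., makes $\kappa=\omega_2$ and preserves \gch. Also, $\PP_{<\gamma}$ has the $\gamma$-c.c.\ for $\gamma\in S$. Thus, in either case,
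\begin{equation}\tag{$*$}
\mbox{if $\gamma\in S$, then $\PP_{<\gamma}$ forces that $\lambda_\gamma$ is a cardinal and $\lambda_\gamma>\aleph_1=2^{\aleph_0}$.}
\end{equation}

We show that the generic family is tangled. Suppose that $p\Vdash\dot c:\kappa\times\Lambda\to\omega$. Consider $\gamma\in S$ with $p\in\PP_{<\gamma}$, and let $G\subseteq\PP_{<\gamma}$ be generic with $p\in G$. No new $\omega$-sequences of ground model sets appear in $V[G]$, so $\mathbb Q=\PP_{\ge\gamma}$ is still countably closed there. By $(*)$, Lemma~3.1 applies in $V[G]$ to $\lambda_\gamma$ and the induced $\mathbb Q$-names for $f_\gamma$ and $c(\gamma,\cdot)\rest\lambda_\gamma$, with
$$d(q)=\{x:(\gamma,x)\in\dom(q)\}.$$
The objects that it produces all belong to $V$.

Hence, in $V$ there are $r_\gamma\le p$ in $\PP_{<\gamma}$, a number $n_\gamma$, a one-to-one sequence $\vec x_\gamma=\langle x_{\gamma,i}:i<\omega\rangle$ in $\lambda_\gamma$, and $q_\gamma^0,q_\gamma^1\in\PP_{\ge\gamma}$ such that
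$$r_\gamma\cup q_\gamma^\varepsilon\Vdash\dot f_\gamma(x_{\gamma,i})=x_{\gamma,i+1}\wedge\dot c(\gamma,x_{\gamma,i})=n_\gamma$$
whenever $i\equiv\varepsilon\pmod2$.

Since $\gamma\in S$, there is $\xi<\gamma$ such that $r_\gamma\in\PP_{<\xi}$ and $\vec x_\gamma$ is a sequence in $\lambda_\xi$. For each $\xi<\kappa$, there are fewer than $\kappa$ such conditions and sequences. By Fodor's Lemma, the triple $(r_\gamma,n_\gamma,\vec x_\gamma)$ has a constant value $(r,n,\vec x)$ on a stationary set. Choose $\gamma_0<\gamma_1<\gamma_2<\gamma_3$ in that set so that $q^0_{\gamma_j},q^1_{\gamma_j}\in\PP_{<\gamma_{j+1}}$ for $j<3$. The five terms of
$$r\cup q^0_{\gamma_0}\cup q^1_{\gamma_1}\cup q^0_{\gamma_2}\cup q^1_{\gamma_3}$$
have disjoint domains, so this is a condition extending $p$. It forces that $n$, the $\gamma_j$'s and $\vec x$ are as Definition~2.2 requires for $\dot c$. \qed

\bigskip

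The constructible universe satisfies \gch, and Mahlo cardinals remain Mahlo in it. So Theorem~B follows from Theorems~2.3 and~3.2.

\section{Some Combinatorics}

Models of \pa\ play no part in this section. Fix function symbols $F_0,F_1,\ldots$ of positive arities, and fix $n<\omega$.

\defn{Definition 4.1}{An {\bf $n$-structure} is a finite, possibly empty, linearly ordered set with partial operations $F_0,\ldots,F_{n-1}$. An {\bf embedding} is an order-preserving injection $e$ such that $F_j(e\bar a)$ is defined iff $F_j(\bar a)$ is, and then $F_j(e\bar a)=eF_j(\bar a)$. Thus, the substructures of an $n$-structure are its closed subsets.}

We will use the following Ramsey theorem for finite models.

\stmt{Theorem 4.2}{{\rm (Hubi\v{c}ka--Ne\v{s}et\v{r}il \cite{hn}; also stated as \cite[Theorem 2.1]{ehn})} Given $n$-structures $C,B$ and $\ell<\omega$, there is an $n$-structure $B'$ such that, for every coloring of the embeddings $C\to B'$ with $\ell$ colors, there is an embedding $h:B\to B'$ for which all the compositions $he$, with $e:C\to B$ an embedding, have the same color.}

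Suppose that any two of the $n$-structures $B_1,\ldots,B_m$ intersect in the same common substructure $Z$. A {\bf free sum} of them over $Z$ is an $n$-structure on their union whose order extends each of their orders and whose operations are the unions of theirs. Free sums always exist, and each $B_i$ is a substructure of any free sum.

So the $n$-structures have a countable Fra\"{\i}ss\'e limit $U$. Finite subsets of $U$ have finite closures, and isomorphisms between finite substructures of $U$ extend to automorphisms. Any $n$-structure extending a finite substructure $W$ of $U$ can be embedded in $U$ over $W$. Let $G$ be the automorphism group of $U$, and let $G_X$ be the pointwise stabilizer of $X$.

The next two lemmas take the usual route to elimination of imaginaries through stabilizers. We give the details because of the linear order.

\stmt{Lemma 4.3}{Let $X,Y\subseteq U$ be finite and closed. If a subgroup $H$ of $G$ includes $G_X$ and $G_Y$, then it includes $G_{X\cap Y}$.}

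\pf Let $Z=X\cap Y$, and let $\iota:X\to U$ be the inclusion. Each embedding $e:X\to U$ extends to some $g\in G$. Since $G_X\le H$, the coset $gH$ depends only on $e$; call it $[e]$. Then $[\iota]=H$, and $[ge]=g[e]$ for all $g\in G$.

Call embeddings $e,e':X\to U$ {\em twins} if:
\begin{itemize}
\item they agree on $Z$, and $eX\cap e'X=eZ$;
\item $eX\cup e'X$ is closed and is a free sum of $eX$ and $e'X$ over $eZ$;
\item for each $x\in X\setminus Z$, the points $ex,e'x$ are adjacent in $eX\cup e'X$.
\end{itemize}
The {\em sign pattern} of a pair of twins records, for each $x\in X\setminus Z$, which of $ex,e'x$ is smaller. Two pairs with the same sign pattern are isomorphic, so some element of $G$ carries one to the other.

\smallskip

{\sf Claim}: If $e,e'$ are twins, then $[e]=[e']$.

\smallskip

It suffices to find one such pair with any given sign pattern. Let $W=\langle X\cup Y\rangle$. Form a free sum over $Y$ of $W$ and a copy $W'$ of $W$. Order it by putting the copy $w'$ of each $w\in W\setminus Y$ immediately before or after $w$, following the given pattern when $w\in X\setminus Z$. Embed this sum in $U$ over $W$. The copying map $W\to W'$ extends to some $h\in G_Y$. The set $X\cup hX$ meets $W$ in $X$ and meets $W'$ in $hX$, so it is closed and is a free sum over $Z$. Thus $\iota$ and $h\rest X$ are twins with the given pattern, and $[h\rest X]=hH=H=[\iota]$. This proves the claim.

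Now let $g\in G_Z$ and $W=\langle X\cup gX\rangle$. Identify the ordered set $W$ with a set of real numbers. For $0\le s\le1$, the map
$$x\longmapsto(1-s)x+s\cdot g(x)$$
is increasing on $X$ and fixes $Z$. There is $\eta>0$ such that each of these maps sends distinct points to points at least $\eta$ apart. Choose $0=s_0<\cdots<s_m=1$, with $m\ge2$, so that the maps for $s_i$ and $s_{i+1}$ differ everywhere by less than $\eta/10$.

For $0<i<m$, perturb the map for $s_i$ on $X\setminus Z$ by less than $\eta/10$, obtaining $e_i$. Do this so that all the values $e_ix$, for $0<i<m$ and $x\in X\setminus Z$, are distinct and lie outside $W$. Let $e_0=\iota$ and $e_m=g\rest X$. For $0<i<m$, copy the operations of $X$ onto $e_iX$. Form the free sum over $Z$ of $W$ and these copies, ordered as real numbers, and embed it in $U$ over $W$.

For each $i<m$, the maps $e_i$ and $e_{i+1}$ differ by less than $3\eta/10$, while each of them keeps distinct points at least $8\eta/10$ apart. Their ranges lie in different summands and include $Z$. So they are twins. By the claim, $gH=[e_m]=[e_0]=H$. \qed

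\stmt{Lemma 4.4}{Let $C$ be an $n$-structure and $\sim$ a $G$-invariant equivalence relation on the set of embeddings $C\to U$. Then there is a closed $D\subseteq C$ such that $e\sim e'$ iff $e\rest D=e'\rest D$.}

\pf Assume that $C\subseteq U$. Let $H\le G$ be the stabilizer of the $\sim$-class of the inclusion map, so $G_C\le H$. By Lemma~4.3, there is a least finite closed $D\subseteq U$ such that $G_D\le H$, and $D\subseteq C$. If $h\in H$, then $G_{hD}=hG_Dh^{-1}\le H$, so $D\subseteq hD$. As $D$ is finite and $h$ preserves order, $h$ fixes $D$ pointwise. Therefore $H=G_D$. So $g\rest C\sim g'\rest C$ iff $g^{-1}g'\in G_D$ iff $g$ and $g'$ agree on $D$. \qed

\defn{Definition 4.5}{An $n$-structure $B$ is {\bf $k$-universal} if every $n$-structure with at most $k$ elements embeds in it. An equivalence relation $E$ on $B^r$ is {\bf $k$-canonical} on $B$ if, for each $n$-structure $C$ with at most $k$ elements and each $\bar c\in C^r$, there is a closed $D\subseteq C$ such that
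$$(e\bar c,e'\bar c)\in E\iff e\rest D=e'\rest D$$
for all embeddings $e,e':C\to B$.}

A free sum over $\varnothing$ of finitely many structures shows that $k$-universal $n$-structures exist.

\stmt{Lemma 4.6}{For all $k,r<\omega$ with $r\ge1$, there is an $n$-structure $B^*$ such that every equivalence relation on $(B^*)^r$ is $k$-canonical on some $k$-universal substructure of $B^*$.}

\pf Call an equivalence relation on $B^r$ {\em bad} if it is $k$-canonical on no $k$-universal substructure of $B$. Pullbacks of bad relations along embeddings are bad. Suppose, for a contradiction, that every $n$-structure carries a bad relation. Write $U$ as the union of an increasing sequence of finite closed sets $U_m$.

Fix $m$. An equivalence relation $E$ on $B^r$ colors each embedding $C\to B$ with the pullback of $E$ to $C^r$. The number of colors is bounded in terms of $C$ and $r$. Apply Theorem~4.2 successively, once for each substructure $C$ of $U_m$. We get $B$ such that, for any $E$, there is an embedding $h:U_m\to B$ that is homogeneous for all these colorings. Take $E$ to be bad, and let $E_m$ be its pullback along $h$. Then $E_m$ is a bad relation on $U_m^r$ that is preserved by all isomorphisms between substructures of $U_m$.

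Some subsequence of the $E_m$'s converges pointwise to an equivalence relation $E_\infty$ on $U^r$. This relation is $G$-invariant, and its restriction to each finite substructure is bad. But, for each $C$ and $\bar c\in C^r$, Lemma~4.4 applies to the relation $(e\bar c,e'\bar c)\in E_\infty$ between embeddings $e,e'$. So $E_\infty$ is $k$-canonical on every finite substructure of $U$, including the $k$-universal ones. This is a contradiction. \qed

\section{Proving Theorem C}

The following theorem of \zfc\ has no restriction on the size of the algebra.

\stmt{Theorem 5.1}{If $\Al$ is exhaustible and $\MM$ is countable and nonstandard, then $\MM$ has a cofinal extension $\NN$ such that $\Lt(\NN/\MM)\cong\Sub(\Al)$.}

\pf Fix an exhaustion. Split each operation of $\Al$ into its restrictions to the individual colors, and list all the pieces as $F_0,F_1,\ldots$, allowing empty ones. The pieces have the same closed sets as $\Al$. Fix a linear order of $A$, and let $\Al_n$ be $A$ with this order and the operations $F_0,\ldots,F_{n-1}$. Every finite subset of $A$ generates a finite substructure of $\Al_n$, and this is an $n$-structure.

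Let $t_0,t_1,\ldots$ list the $\MM$-definable functions of positive arities. For standard $n$, Definitions~4.1 and~4.5 make sense in $\MM$, with $k$ ranging over $M$. Call an $n$-structure of $\MM$ {\em universal} if it is $k$-universal for every standard $k$. We construct $B_0,B_1,\ldots$ in $\MM$ such that:
\begin{itemize}
\item[(B1)] $B_n$ is a universal $n$-structure;
\item[(B2)] the reduct of $B_{n+1}$ omitting $F_n$ is a substructure of $B_n$;
\item[(B3)] the relation $t_n(\bar x)=t_n(\bar y)$ is $k$-canonical on $B_n$ for all standard~$k$.
\end{itemize}

To get $B_n$, we first find a universal $n$-structure $B'$ whose reduct, if $n>0$, is a substructure of $B_{n-1}$. For $n=0$, use a linear order of nonstandard length. For $n>0$ and standard $k$, take a standard $k$-universal $n$-structure, embed its reduct in $B_{n-1}$, and copy $F_{n-1}$ onto the image. So there is a $k$-universal $B'$ of the required sort for every standard $k$. By overspill, there is one for some nonstandard $k$.

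Next, for each standard $k$, the standard structure $B^*$ from Lemma~4.6 embeds in $B'$. So $B'$ has a $k$-universal substructure on which the relation in (B3) is $k$-canonical. By overspill, this also holds for some nonstandard $k$, and we let $B_n$ be such a substructure. Notice that Lemma~4.6 has been applied only to standard structures.

Take variables $x_a$ for $a\in A$. For each $n$ and each finite substructure $C$ of $\Al_n$, there is a formula with parameters from $M$ saying that
$$a\mapsto x_a\mbox{ is an embedding of $C$ into $B_n$.}$$
By (B2), any finitely many of these formulas follow from a single one, with a larger $n$ and a larger $C$. By (B1), each one is satisfiable in $\MM$. So they are all realized in an extension of $\MM$, by elements that we again call $x_a$.

For $X\subseteq A$, write $\MM[X]$ for $\MM(\{x_a:a\in X\})$, and let $\NN=\MM[A]$. All the $x_a$'s belong to $B_0$, and every $\MM$-definable function is bounded in $\MM$ on tuples from $B_0$. So $\NN$ is a cofinal extension of $\MM$. We establish three facts.

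\smallskip

{\sf Fact 1}: If $F_j(\bar a)=b$, then $x_b\in\MM(x_{\bar a})$.

\smallskip

This is because $x_b=F_j(x_{\bar a})$ in $B_{j+1}$.

\smallskip

{\sf Fact 2}: For each $z\in N$, there is a finite $D\subseteq A$ such that $\MM(z)=\MM[D]$.

\smallskip

If $z\in M$, let $D=\varnothing$. Otherwise, write $z=t_n(x_{\bar a})$ and let $C$ be the substructure of $\Al_n$ generated by $\bar a$. By (B3), there is $D\subseteq C$ such that, for all embeddings $e,e':C\to B_n$,
$$t_n(e\bar a)=t_n(e'\bar a)\iff e\rest D=e'\rest D.$$
This is true in $\MM$ and hence in $\NN$. So $z$ is the common value of $t_n(e\bar a)$ for the embeddings $e$ that extend $\langle x_a:a\in D\rangle$. Conversely, $\langle x_a:a\in D\rangle$ is the common restriction to $D$ of the embeddings $e$ with $t_n(e\bar a)=z$. Each is therefore definable from the other over $\MM$.

\smallskip

{\sf Fact 3}: If $X\subseteq A$ is closed and $b\in A\setminus X$, then $x_b\notin\MM[X]$.

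\smallskip

Suppose that $x_b=t(x_{\bar a})$, where $t$ is $\MM$-definable and $\bar a$ is a possibly empty tuple from $X$. Let $t_n(\bar y,z)$ be the characteristic function of $t(\bar y)=z$. Let $C$ be the substructure of $\Al_n$ generated by $\bar a$ and $b$, and let $D\subseteq C$ be given by (B3) for the tuple $(\bar a,b)$.

A free sum of three disjoint copies of $C$ embeds in $B_n$. If $D\ne\varnothing$, these copies give three different values of $t_n$, which is impossible. So $D=\varnothing$, and $t_n(e\bar a,eb)$ has the same value for all embeddings $e:C\to B_n$. In $\NN$, the embedding $a\mapsto x_a$ shows that this value is $1$. Thus, $t(e\bar a)=eb$ for all $e$. But a free sum of two copies of $C$ over its substructure $C\cap X$ also embeds in $B_n$. This gives two embeddings that agree on $\bar a$ and differ at $b$, a contradiction.

\smallskip

By Fact~3, the map $X\mapsto\MM[X]$ is an order embedding of $\Sub(\Al)$ into $\Lt(\NN/\MM)$. Given $\KK\in\Lt(\NN/\MM)$, let $X=\{a:x_a\in K\}$. This set is closed by Fact~1, and $\KK=\MM[X]$ by Fact~2. So the map is an isomorphism. \qed

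\stmt{Corollary 5.2}{Let $L$ be an algebraic lattice, of any weight, in which there are only finitely many compact elements below each compact element. Then $L$ is a substructure lattice.}

\pf The algebra of Proposition~1.2 is locally finite, so a constant coloring is an exhaustion. Apply Theorem~5.1 to a nonstandard prime model. \qed

\bigskip

Theorem~C follows from Proposition~1.2, Theorem~5.1 and the next two lemmas.

\stmt{Lemma 5.3}{Every algebra of size at most $\aleph_1$ is exhaustible.}

\pf Write $A$ as the union of a continuous chain of countable closed sets $A_\xi$, $\xi<\omega_1$, with $A_0=\varnothing$. An instance has {\em rank} $\xi$ if all its arguments are in $A_{\xi+1}$ but not all are in $A_\xi$. There are countably many instances of each rank; color them in a one-to-one way.

Fix $n$. We show by induction on $\xi$ that each finite $X\subseteq A_\xi$ is included in a finite $n$-closed subset of $A_\xi$. Only the successor step needs an argument. Given finite $X\subseteq A_{\xi+1}$, let $X'$ consist of $X$ and the values of the finitely many instances of rank $\xi$ and color at most $n$. Let $Y\subseteq A_\xi$ be a finite $n$-closed set including $X'\cap A_\xi$. An instance with arguments in $X'\cup Y$ either has rank $\xi$ or has all its arguments in $Y$. So $X'\cup Y$ is $n$-closed. \qed

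\stmt{Lemma 5.4}{If $\kappa$ is infinite and $\ma_\kappa$ holds, then every algebra of size at most $\kappa$ is exhaustible.}

\pf A condition $p$ consists of a coloring $c_p$ of finitely many instances and a finite set $R_p$ of pairs $(X,n)$, with $X\subseteq A$ finite and $n<\omega$. We require that if $(X,n)\in R_p$, then $X$ contains the value of every instance that has its arguments in $X$ and is given a color at most $n$ by $c_p$. Conditions are extended by enlarging both components.

For each instance, the conditions coloring it are dense: use a color greater than every $n$ occurring in $R_p$. For each finite $Y\subseteq A$ and each $n$, the conditions having some $(X,n)\in R_p$ with $Y\subseteq X$ are dense: let $X$ consist of $Y$ and the values of all instances colored so far. A filter meeting these $\kappa$ dense sets yields an exhaustion.

It remains to check the countable chain condition. Let $s_p$ be the finite set of all arguments of instances in $\dom(c_p)$ and all elements of sets occurring in $R_p$. Given uncountably many conditions, we may assume that the $s_p$'s form a $\Delta$-system with root $Z$. Only countably many instances have all their arguments in $Z$. So there are two of the conditions, $p$ and $q$, such that $c_p$ and $c_q$ have the same restriction to these instances.

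An instance in $\dom(c_p)\cap\dom(c_q)$ has its arguments in $Z$, so $c_p\cup c_q$ is a function. If $(X,n)\in R_q$ and an instance in $\dom(c_p)$ has its arguments in $X$, then these arguments are in $Z$, so $c_q$ already gives that instance the same color. The same holds with $p$ and $q$ interchanged. Hence $(c_p\cup c_q,R_p\cup R_q)$ is a common extension of $p$ and $q$. \qed

\section{Proving Theorem D}

The implication $(3)\Longrightarrow(2)$ comes from Proposition~1.2 and Theorem~5.1. For $(2)\Longrightarrow(1)$, use a nonstandard prime model. We prove $(1)\Longrightarrow(3)$.

Let $\Al$ be an algebra, which we may assume is infinite, and let $\mu=(2^{|A|})^+$. Form an algebra $\Al'$ by adjoining distinct new elements $l_\xi,r_\xi$, $\xi<\mu$, called {\em keys}. Each operation $f$ of $\Al$ is replaced by the operation
$$f'(l_\xi,r_\zeta,\bar a)=f(\bar a)\qquad(\xi,\zeta<\mu,\ \bar a\in\dom(f)),$$
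undefined elsewhere. Any subset of $A$ together with at most one key is closed in $\Al'$. So is any closed subset of $\Al$ together with any set of keys.

By (1), $\Sub(\Al')\cong\Lt(\NN/\MM)$ for some $\NN$ and some countable $\MM$. Regard the universe of $\Al'$ as a subset of $N$, as in Lemma~1.4. There are at most $2^{|A|}$ types over $\MM(A)$, so four of the pairs $(l_\xi,r_\xi)$ have the same type over $\MM(A)$. Call these pairs $y_0,y_1,y_2,y_3$, and let $P$ be the set of the eight keys occurring in them.

List the $\MM$-definable functions of arity at least $3$ as $t_0,t_1,\ldots$. By Lemma~1.4(1), for each instance $(f,\bar a)$ of $\Al$, there is $j$ such that $t_j(y_0,\bar a)=f(\bar a)$. Give the instance the least such $j$ as its color. The same equation then holds with $y_1$, $y_2$ or $y_3$ in place of $y_0$. We show that this coloring is an exhaustion.

Fix $n$ and a finite $X\subseteq A$. Let $Z$ be the least $n$-closed set including $X$, let $Y$ be the closure of $X$ in $\Al$, and let $\KK=\MM(Y)$. By Lemma~1.4(2), $P$ is free over $\KK$.

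Consider the formal terms built from constants for the elements of $X$ and symbols for the functions $t_j(y,\cdot)$, $j\le n$, where $y$ is a variable pair. Since there are only finitely many symbols, these terms can be evaluated by recursion in \pa. Thus, there is a $\KK$-definable function $V(y,z)$ such that, for standard $i$, $V(y,i)$ is the value of the term with G\"odel number $i$, and is $0$ if there is no such term. Each element of $Z$ has the form $V(y_0,i)$ with $i$ standard. Define
$$u(z)=\begin{cases}V(y_0,z)&\mbox{if }V(y_0,z)=V(y_1,z),\\0&\mbox{otherwise,}\end{cases}$$
and define $v$ in the same way from $y_2$ and $y_3$.

Let $i$ be standard. The four pairs have the same type over $\KK$. So if one of the four values $V(y_j,i)$ is in $K$, then all four are equal, and $u(i)=v(i)$ is their common value. If none is in $K$, then $u(i)=v(i)=0$, because
$$\KK(y_0)\cap\KK(y_1)=\KK=\KK(y_2)\cap\KK(y_3).$$
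Hence $u$ and $v$ agree on $\omega$. Since $Z\subseteq K$, we also have $Z\subseteq\{u(i):i<\omega\}$.

By Lemma~2.1, there are a key $p$ and $w\in\KK(p)$ such that $(w)_i=u(i)$ for all $i<\omega$. Let $Y_0\subseteq Y$ be finite with $w\in\MM(Y_0\cup\{p\})$. Then $Z\subseteq\MM(Y_0\cup\{p\})$. As $Y_0\cup\{p\}$ is closed in $\Al'$, Lemma~1.4(1) gives $Z\subseteq Y_0$. So $Z$ is finite, and Theorem~D is proved. \qed

\bigskip

Two questions remain open.

\defn{Question 6.1}{Is it consistent that every algebra is exhaustible? In particular, does this hold in the constructible universe?}

By Theorem~D, a positive answer would make the statement ``every $\aleph_1$-algebraic lattice is a substructure lattice'' independent of \zfc\ with no bound on the weight. A negative answer to the first part would give a counterexample in \zfc. By Theorem~C, such a counterexample could not be proved to have weight less than $2^{\aleph_0}$.

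\defn{Question 6.2}{Is the Mahlo cardinal needed for a counterexample of weight $\aleph_2$?}

\end{document}
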